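\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\def\R{\mathbb R}
\def\p{\partial}
\def\na{\nabla}
\def\e{\varepsilon}
\def\s{\sigma}
\def\om{\omega}
\def\cN{\mathcal N}
\def\Id{{\rm Id}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\as}{as}
\newcommand{\w}[1]{\langle #1\rangle}

\begin{document}

\title[Yudovich solutions of 2-D ideal MHD]{Striated regularity and Yudovich solutions of the 2-D ideal incompressible MHD system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local existence and uniqueness for the 2-D ideal incompressible MHD system with bounded initial vorticity and current. Further regularity is required only near the zeros of the initial magnetic field. In particular, vortex and current patches of any shape are allowed if their boundaries avoid these zeros. The obstacle is that the double Riesz transforms in the vorticity equation are unbounded on $L^\infty$. Following an idea of Chemin, in the form used by Paicu and Zhang for discontinuous viscosities, we estimate these operators in spaces of regularity along a transported vector field, here the magnetic field itself. As a second application, we obtain global solutions with bounded initial vorticity and current in a strong background field.
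\end{abstract}

\maketitle

\section{Introduction}

This paper treats the two-dimensional ideal incompressible MHD system when the initial vorticity and current are merely bounded. We solve it first locally in time, and then globally in the presence of a strong magnetic field. The system is
\begin{equation}\label{MHD}
\left\{\begin{array}{l}
\p_tu+u\cdot\na u-b\cdot\na b+\na\Pi=0,\qquad (t,x)\in\R^+\times\R^2,\\
\p_tb+u\cdot\na b-b\cdot\na u=0,\\
\dive u=\dive b=0,\qquad (u,b)|_{t=0}=(u_0,b_0),
\end{array}\right.
\end{equation}
where $u$ is the velocity, $b$ the magnetic field and $\Pi$ the total pressure. The vorticity is $\om=\curl u$ and the current is $j=\curl b$. The Els\"asser fields $z^\pm=u\pm b$ and their curls $\om^\pm=\om\pm j$ satisfy
\begin{gather}
\p_tz^\pm+z^\mp\cdot\na z^\pm+\na\Pi=0,\label{Els}\\
\p_t\om^\pm+z^\mp\cdot\na\om^\pm=-\as(\na z^\pm\,\na z^\mp),\label{vort}
\end{gather}
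where $(\na z)_{ik}=\p_kz^i$ and $\as A=A_{21}-A_{12}$.

When $b=0$, the right-hand side of \eqref{vort} vanishes, and one has the following classical result.

\begin{thm}[Yudovich \cite{Y}]
If $\om_0\in L^1\cap L^\infty(\R^2)$, the Euler system has a unique global solution with $\om\in L^\infty(\R^+;L^1\cap L^\infty)$. Its velocity is log-Lipschitz.
\end{thm}

Whether \eqref{MHD} has solutions of this type, even for a short time, is the problem raised by Hmidi \cite{H}. The right-hand side of \eqref{vort} is quadratic in double Riesz transforms of $\om^\pm$, so no $L^\infty$ or $L^p$ estimate closes. Terms of this kind cause ill-posedness in $L^\infty$ in many fluid models \cite{EM}.

The classical local theory of \eqref{MHD} requires Lipschitz data, in $H^s$ with $s>2$ \cite{S,CKS} or in critical Besov spaces \cite{MY,CF}. Hmidi \cite{H} solved the problem for vortex patches whose boundary is smooth and lies on a magnetic field line. The null structure of \eqref{MHD} in Lagrangian coordinates has also been used by H.~Zhang \cite{Z} to reach $H^s$ with $s>3/2$ for a non-zero initial field. (We quote this preprint from memory and use nothing from it.) Bounded vorticity gives only $H^1$ regularity, and even a smooth patch does not give $H^{3/2}$. Global solutions near a constant field were found by Bardos, Sulem and Sulem \cite{BSS} in weighted H\"older spaces, and later in weighted Sobolev spaces \cite{CL,HXY}. These solutions have continuous vorticity.

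Our starting point is the work of Paicu and Zhang \cite{PZ} on the Navier--Stokes system with a discontinuous viscosity, where the same unboundedness occurs. After Chemin \cite{C}, they use the fact that a double Riesz transform is controlled by regularity along a non-degenerate transported vector field. They then absorb a rough coefficient which is regular along that field and close to a constant.

In \eqref{MHD} the magnetic field is such a vector field, but our data have no regularity along it. Two observations make up for this. First, the estimate of the Riesz transforms survives at regularity zero, in the Zygmund scale along the field lines. Second, the frozen-in law gives the Jacobian matrices of the flows of $z^\pm$ one more derivative along these lines. The Jacobian matrices can therefore play the part of the viscosity in \cite{PZ}. They are also H\"older continuous in time with an exponent above $1/2$, so the nonlinearity can be estimated as a Young integral.

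\begin{defi}\label{defsol}
A solution of \eqref{MHD} on $[0,T]$ is a pair of divergence free fields $z^\pm\in L^\infty([0,T]\times\R^2)$ with $\na z^\pm\in L^\infty([0,T];L^2)$ and
$$z^\pm(t)=z_0^\pm-\int_0^t\mathbb P(z^\mp\cdot\na z^\pm)\,dt',$$
where $\mathbb P$ is the Leray projector. It is called smooth if $\na z^\pm\in C([0,T];H^k)$ for all $k$.
\end{defi}

Here is our first result.

\begin{thm}\label{thm1}
Let $u_0,b_0$ be bounded divergence free fields with $\om_0,j_0\in L^2\cap L^\infty(\R^2)$. Assume that, for some positive $M,\delta$ and $\alpha$,
\begin{equation}\label{hyp}
\begin{split}
&\|z_0^\pm\|_{L^\infty}+\|\om_0^\pm\|_{L^\infty}\le M,\quad\text{and}\quad
|\om_0^\pm(x)-\om_0^\pm(x')|\le M|x-x'|^\alpha\\
&\text{whenever $x,x'$ lie in a disc of radius at most $1$ on which $|b_0|<2\delta$.}
\end{split}
\end{equation}
Then there is $T=T(M,\delta,\alpha)>0$ such that \eqref{MHD} has a unique solution on $[0,T]$. It satisfies
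$$u,b\in L^\infty([0,T];LL),\qquad \na u,\na b\in L^\infty([0,T];L^p)\quad\text{for all }p\in[2,\infty[.$$
Moreover, the flows of $u$, $z^+$ and $z^-$ are bi-Lipschitz, uniformly on $[0,T]$.
\end{thm}

The same estimates give global solutions in a strong field.

\begin{thm}\label{thm2}
Let $\mu\in\,]1,2]$. There are $\e_0,C>0$, depending only on $\mu$, with the following property. Let $B>0$ and $\e\le\e_0$. Let $u_0,b_0$ be divergence free, with $\om_0,j_0\in L^2$ and
\begin{equation}\label{small}
|z_0^\pm(x)\mp Be_1|+|\om_0^\pm(x)|\le\e B\w{x_1}^{-\mu}.
\end{equation}
Then \eqref{MHD} has a unique global solution. For all $t\ge0$,
$$|z^\pm(t,x)\mp Be_1|\le C\e B\w{x_1\pm Bt}^{-\mu},\qquad \|z^\pm(t)\mp Be_1\|_{LL}\le C\e B,$$
and the flows $Y_t^\pm$ of $z^\pm$ satisfy $\|\na Y_t^\pm-\Id\|_{L^\infty}\le C\e$.
\end{thm}

\begin{rmk}
\begin{itemize}
\item If $\inf|b_0|>0$, the H\"older condition in \eqref{hyp} is empty for small $\delta$. Theorem \ref{thm1} then applies to all $\om_0,j_0\in L^2\cap L^\infty$, with no smallness.
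\item Theorem \ref{thm1} applies to $\om_0={\bf 1}_{D_1}$ and $j_0={\bf 1}_{D_2}$ for any bounded measurable sets such that $b_0\ne0$ on $\p D_1\cup\p D_2$. Neither tangency nor smoothness of the boundaries is needed.
\item Theorem \ref{thm2} applies to any bounded, compactly supported $\om_0,j_0$ with mean zero, once $B$ is large enough.
\item The flow of a Yudovich solution of the Euler system need not be Lipschitz \cite{BC}. In this respect the magnetic field improves the regularity.
\item We do not claim that $\om$ and $j$ stay bounded, or that patch boundaries stay smooth. The case where $b_0$ vanishes at a point near which $\om_0$ or $j_0$ is merely bounded remains open.
\end{itemize}
\end{rmk}

\noindent{\bf Notations.} We write $\w r=(1+r^2)^{1/2}$, $\p_{b_0}=b_0\cdot\na$ and
$$\|f\|_{LL}=\|f\|_{L^\infty}+\sup_{0<|x-x'|\le1}\frac{|f(x)-f(x')|}{|x-x'|\log(e/|x-x'|)}.$$
The operators $\Delta_k$ ($k\ge-1$) and $S_k$ are the inhomogeneous Littlewood--Paley operators in one variable, and $C_*^\s=B^\s_{\infty,\infty}(\R)$. A subscript $t$ denotes the value at time $t$. Norms of matrices are sums of the norms of their entries.

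\section{Outline of the proof}

This section states the {\it a priori} estimates and deduces the two theorems from them. Unless otherwise stated, constants depend only on $M,\delta,\alpha$ and on the exponent $\s$ introduced below. We may assume $\alpha\le1/8$. Recall that \eqref{hyp} implies $\|z_0^\pm\|_{LL}\le CM$.

Let $z_0^\pm$ be bounded, with $\na z_0^\pm\in H^k$ for all $k$. The usual energy method, applied to $z^\pm-z_0^\pm$, gives a smooth solution on a maximal interval $[0,T^*[$. For $z=(z^+,z^-)$ one has the standard inequalities
\begin{gather*}
\frac d{dt}\|\na z\|_{H^k}\le C_k\|\na z\|_{L^\infty}\|\na z\|_{H^k},\\
\|\na z\|_{L^\infty}\le C(1+\|z\|_{LL})\log(e+\|\na z\|_{H^2}).
\end{gather*}
Hence
\begin{equation}\label{crit}
T^*<\infty\quad\Longrightarrow\quad\sup_{t<T^*}\|z(t)\|_{LL}=\infty.
\end{equation}
Propositions \ref{P1}--\ref{P7} concern such a smooth solution, whose data satisfy \eqref{hyp}.

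Let $\Phi_t$ be the flow of $u$, and let $\Psi_s$ be the flow of $b_0$. The second equation of \eqref{MHD} says that $b_t\circ\Phi_t=\na\Phi_t\,b_0$. Therefore $Y_t^\pm=\Phi_t\circ\Psi_{\pm t}$ is the flow of $z^\pm$. We set
$$F^\pm=\na Y^\pm,\qquad G^\pm=(F^\pm)^{-1},\qquad v^\pm=z^\pm\circ Y^\mp.$$
Then
\begin{equation}\label{id1}
Y_t^\pm=Y_t^\mp\circ\Psi_{\pm2t},\qquad b_t\circ Y_t^\pm=F_t^\pm b_0,
\end{equation}
\begin{equation}\label{id2}
\na z^\pm\circ Y^\mp=\na v^\pm\,G^\mp,\qquad \p_tv^\pm=-\na\Pi\circ Y^\mp.
\end{equation}
Since $\det F^\pm=1$, the entries of $G^\pm-\Id$ are those of $F^\pm-\Id$, up to order and sign. So all bounds on $F^\pm-\Id$, or on increments of $F^\pm$, also hold for $G^\pm$.

We measure regularity along the lines of $b_0$ only. Fix $\theta\in C_c^\infty(]-2,2[)$ equal to $1$ on $[-1,1]$. For $0\le\s\le1$, put
$$|f|_{\s,y}=\big\|\theta(s)f(\Psi_s(y))\big\|_{C_*^\s},\qquad \|f\|_\s=\sup_{y\in\R^2}|f|_{\s,y}.$$
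These norms are invariant under composition with $\Psi_s$. From now on $\s\in\,]0,1/4]$ is fixed. By Lemma \ref{LA1},
\begin{equation}\label{alg}
\begin{gathered}
\|f\|_0\le C\|f\|_{L^\infty}\le C'\|f\|_\s,\qquad \|fg\|_\s\le C\|f\|_\s\|g\|_\s,\\
|fg|_{0,y}\le C\|f\|_\s|g|_{0,y},\\
\|f\|_1\le C(\|f\|_0+\|\p_{b_0}f\|_0),\qquad |f|_{\s,y}\le|f|_{0,y}^{1-\s}|f|_{1,y}^\s.
\end{gathered}
\end{equation}
A {\it weight} is a smooth function $m$ that lies between two positive constants and satisfies $|\na m|\le2m$. For $|s|\le3$, the function $m(\Psi_s(y))/m(y)$ and its reciprocal have bounded Lipschitz norms. Hence
\begin{equation}\label{wt}
C^{-1}|f|_{\s',y}\le m(y)\,|f/m|_{\s',y}\le C|f|_{\s',y}\qquad\text{for }\s'\in\{0,\s\}.
\end{equation}
Weights are needed only for Theorem \ref{thm2}. Finally, let $\cN=\{|b_0|<\delta\}$.

In Section \ref{S3} we prove the basic elliptic estimate. It plays the role of \cite[Proposition 2.4]{PZ}, at regularity zero.

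\begin{prop}\label{P1}
Let $v$ be a smooth vector field with $v$ and $\na v$ bounded, and let $m$ be a weight. Then
\begin{gather}
\Big\|\frac{\na v}m\Big\|_0\le C\Big(\Big\|\frac{\dive v}m\Big\|_0+\Big\|\frac{\curl v}m\Big\|_0+\Big\|\frac vm\Big\|_{L^\infty}+\Big\|\frac{\na v}m\Big\|_{L^\infty(\cN)}\Big),\label{ell}\\
\Big\|\frac vm\Big\|_{LL}\le C\Big(\Big\|\frac{\na v}m\Big\|_0+\Big\|\frac vm\Big\|_{L^\infty}+\Big\|\frac{\na v}m\Big\|_{L^\infty(\cN)}\Big).\label{emb}
\end{gather}
\end{prop}

The next two propositions are proved in Section \ref{S4}. The first one contains the gain due to the frozen-in law.

\begin{prop}\label{P2}
Assume that $\|F^\pm-\Id\|_\s\le1$ and $\|\na v^\pm\|_0\le N$ on $[0,T]$, for both signs. If $0\le t'\le t\le T$ and $t-t'\le1$, then
\begin{equation}\label{Finc}
|F^\pm_t-F^\pm_{t'}|_{\s,y}\le CN^\s\Big(\int_{t'}^t|\na v_\tau^\pm|_{0,\Psi_{\pm2\tau}(y)}\,d\tau\Big)^{1-\s}\le CN|t-t'|^{1-\s}.
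\end{equation}
\end{prop}

\begin{prop}\label{P3}
There is $\eta\in\,]0,1[$ with the following property. Fix a sign and write $v=v^\pm$, $G=G^\mp$. Let $I$ be a compact time interval with $|I|\le1$. Let $m_1$, $m_2$ and $m=m_1m_2$ be weights, with $m_2\le4$. Assume that $\Gamma|I|^{1-\s}\le\eta$ and that, for all $t,t'\in I$,
\begin{gather*}
\|G_t-\Id\|_\s\le\eta,\qquad \|(G_t-G_{t'})/m_2\|_\s\le\Gamma|t-t'|^{1-\s},\\
\|\na v_t/m_1\|_0\le N,\qquad \|\p_tv/m\|_{L^\infty}+\|\na\p_tv/m\|_{L^\infty(\cN)}\le P.
\end{gather*}
Then, for all $t,t'\in I$,
$$\|(\na v_t-\na v_{t'})/m\|_0\le C(\Gamma N+P)|t-t'|^{1-\s}.$$
\end{prop}

We decrease $\eta$ so that $\|F^\pm-\Id\|_\s\le\eta$ implies $\|F^\pm-\Id\|_{L^\infty}\le1/2$. Under this condition $Y^\pm$ is bi-Lipschitz with constant $2$.

Near the zeros of $b_0$ we use H\"older estimates instead. They are derived in Section \ref{S5}.

\begin{prop}\label{P4}
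One has $\|\na z_0^\pm\|_{L^\infty(\cN)}\le C$. For every $L\ge1$ there are $T_1,C_1>0$, depending only on $L,M,\delta,\alpha$, such that the following holds. If $T\le T_1$ and $\|z^\pm\|_{LL}\le L$ on $[0,T]$, then
$$\|\na^2\Pi\circ Y^\pm\|_{L^\infty([0,T]\times\cN)}\le C_1.$$
\end{prop}

Sections \ref{S6} and \ref{S7} combine these results into the two main bounds.

\begin{prop}\label{P5}
Let $\s=1/4$. There are $T_0\in\,]0,1]$ and $L$, depending only on $M,\delta,\alpha$, such that for all $t,t'\in[0,T_0]\cap[0,T^*[$,
\begin{equation}\label{apri}
\begin{gathered}
\|z_t^\pm\|_{LL}\le L,\qquad \|F^\pm_t-\Id\|_{L^\infty}\le1/2,\\
\|F^\pm_t-F^\pm_{t'}\|_{L^\infty}\le L|t-t'|^{1-\s}.
\end{gathered}
\end{equation}
\end{prop}

\begin{prop}\label{P6}
Assume \eqref{small} with $B=1$, and let $\s=(\mu-1)/(2\mu)$. If $\e$ is small enough in terms of $\mu$, then \eqref{apri} and the three bounds of Theorem \ref{thm2} hold on $[0,T^*[$. The constants depend only on $\mu$.
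\end{prop}

The last two estimates are proved in Section \ref{S8}.

\begin{prop}\label{P7}
If \eqref{apri} holds on $[0,T]$ and $2\le p<\infty$, then
$$\|\na z^\pm\|_{L^\infty([0,T];L^p)}\le C(p,L,\s,T)\|\om_0^\pm\|_{L^p}.$$
\end{prop}

\begin{prop}\label{P8}
Let $z$ and $\tilde z$ be solutions on $[0,T]$ in the sense of Definition \ref{defsol}, with $z_0-\tilde z_0\in L^2$. Assume that $\|z\|_{LL}+\|\na z\|_{L^2}+\|\na\tilde z\|_{L^2}\le L$ on $[0,T]$. There is $\tau=\tau(L)>0$ such that $D(t)=\|z_t-\tilde z_t\|_{L^2}$ satisfies
$$D(t)^2\le2D(t')\qquad\text{if }\ 0\le t-t'\le\tau\ \text{ and }\ D(t')\le1/2.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $z_{0,n}^\pm$ be the mollification of $z_0^\pm$ at scale $1/n$. Since $\na z_0^\pm\in L^2$, we have $z_{0,n}^\pm-z_0^\pm\to0$ in $L^2$. Since $b_0$ is uniformly continuous, these data satisfy \eqref{hyp} with $\delta/2$ in place of $\delta$ for large $n$.

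By Proposition \ref{P5} and \eqref{crit}, the corresponding smooth solutions $z_n$ exist on a common interval $[0,T_0]$ and satisfy \eqref{apri} there. By Proposition \ref{P7}, $\na z_n$ is bounded in $L^\infty([0,T_0];L^p)$ for every $p\in[2,\infty[$. Applying Proposition \ref{P8} finitely many times shows that $z_n-z_0$ is a Cauchy sequence in $C([0,T_0];L^2)$. The $LL$ bound then makes the convergence uniform.

Thus $z_n^\mp\cdot\na z_n^\pm$ converges weakly in $L^2([0,T_0]\times\R^2)$ to $z^\mp\cdot\na z^\pm$. The limit $z$ is therefore a solution, and it inherits the $LL$ and $L^p$ bounds. Proposition \ref{P8} with $D(0)=0$ gives uniqueness.

The flows $Y_n^\pm$ are bi-Lipschitz with constant $2$. For smooth solutions, \eqref{id1} gives $\Phi_t=Y_t^-\circ(Y_{t/2}^-)^{-1}\circ Y^+_{t/2}$, so the flow of $u_n$ is bi-Lipschitz with constant $8$. By Osgood's lemma, these flows converge to those of the limit fields.
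\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Replacing $z(t,x)$ by $B^{-1}z(t/B,x)$ reduces the problem to $B=1$. Mollification preserves \eqref{small}, up to a fixed factor in $\e$. By Proposition \ref{P6} and \eqref{crit}, the approximate solutions are global and satisfy the asserted bounds. The preceding proof now applies on every interval $[0,T]$.
\end{proof}

\section{The striated estimate of $\na v$}\label{S3}

We begin with straight field lines. For a function $g$ on $\R^2$, let
$$\|g\|_\flat=\sup_{x_2}\|g(\cdot,x_2)\|_{C^0_*}.$$
In this section $\Delta_k$ and $S_k$ act on $x_1$.

\begin{lem}\label{Lflat}
For every $V\in C_c^\infty(\R^2;\R^2)$,
\begin{gather*}
\|\na V\|_\flat\le C(\|\dive V\|_\flat+\|\curl V\|_\flat+\|V\|_{L^\infty}),\\
\|V\|_{LL}\le C(\|\na V\|_\flat+\|V\|_{L^\infty}).
\end{gather*}
\end{lem}

\begin{proof}
Identify $V$ with $V^1+iV^2$, and let $f=\dive V+i\curl V=(\p_1-i\p_2)V$. The Fourier transform in $x_1$ satisfies $\p_2\hat V=\xi\hat V+i\hat f$. Since $V$ has compact support,
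$$\hat V(\xi,x_2)=\mp i\int_0^\infty e^{-\tau|\xi|}\hat f(\xi,x_2\pm\tau)\,d\tau\qquad\text{for }\pm\xi>0.$$
Let $\varphi$ be smooth, with compact support in one of the two open half-lines. The inverse Fourier transform of $\varphi(2^{-k}\xi)e^{-\tau|\xi|}$ has $L^1$ norm at most $Ce^{-c2^k\tau}$. Therefore
$$\|\Delta_kV\|_{L^\infty}\le C2^{-k}\|\Delta_kf\|_{L^\infty}\qquad\text{for }k\ge0.$$
Bernstein's inequality gives $\|\p_1V\|_\flat\le C(\|f\|_\flat+\|V\|_{L^\infty})$. The transversal derivative is recovered from the equation, as $\p_2V=if-i\p_1V$. This proves the first inequality.

For the second one, normalize its right-hand side to $1$. Then $\|V-S_kV\|_{L^\infty}\le C2^{-k}$ and $\|\na S_kV\|_{L^\infty}\le C(k+1)$. Choose $2^{-k}\sim|x-x'|$ to conclude.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
We have $|\na(v/m)-\na v/m|\le C|v/m|$, so it is enough to treat $m=1$.

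Fix $y_0$ with $|b_0(y_0)|\ge\delta/2$. After a rigid motion, $y_0=0$ and $b_0(0)=\beta e_1$ with $\beta\ge\delta/2$. Write $b_0=\beta(\p_2\phi,-\p_1\phi)$ with $\phi(0)=0$, and set
$$\Xi(y)=(y_1,\phi(y)).$$
Then $\na\Xi(0)=\Id$, and $\na\Xi$ is bounded in $C^{1/2}$. Let $Q_r=\,]-r,r[^2$. For $r\le r_0(M,\delta)$, the map $\Xi$ is a diffeomorphism from a neighborhood of $0$ onto $Q_{3r}$, and $|\na\Xi-\Id|\le Cr^{1/2}\le1/2$ on that neighborhood. We write $\tilde f=f\circ\Xi^{-1}$.

Each horizontal segment of $Q_{3r}$ is the image of an arc of a field line. Along this arc, $dy_1/ds=b_0^1$ lies in $[\delta/4,M]$ and is bounded in $C^{1/2}$. So $s\mapsto y_1$ is a $C^{3/2}$ change of variable with uniform bounds.

Take $\zeta\in C_c^\infty(Q_{2r})$ equal to $1$ on $Q_r$, and let $\ell=r/(8M)$. Lemma \ref{LA1} gives
\begin{equation}\label{chart}
\|\zeta\tilde f\|_\flat\le C_r\|f\|_0,\qquad
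\big\|\theta(s/\ell)f(\Psi_s(y_0))\big\|_{C_*^0}\le C_r\|\zeta\tilde f\|_\flat.
\end{equation}

Let $V=\zeta\tilde v$ and $A=\widetilde{\na\Xi}$. By the chain rule,
$$\zeta\,\widetilde{\na v}=\na V+\na V(A-\Id)-(\tilde v\otimes\na\zeta)A.$$
Multiply $A-\Id$ by a cutoff at scale $r$ which equals $1$ on $Q_{2r}$ and is supported in $Q_{3r}$. The product is $O(r^{1/2})$ in $L^\infty$ and $O(1)$ in $C^{1/2}$, hence $O(r^{1/4})$ in $C^{1/4}$. Consequently,
\begin{equation}\label{pert}
\|\zeta\,\widetilde{\na v}-\na V\|_\flat\le Cr^{1/4}\|\na V\|_\flat+C_r\|v\|_{L^\infty},
\end{equation}
where the first constant does not depend on $r$.

Take the trace and the antisymmetric part in \eqref{pert}, and apply Lemma \ref{Lflat}. Fix $r=r(M,\delta)$ so small that the term $Cr^{1/4}\|\na V\|_\flat$ can be absorbed. With \eqref{chart}, we get
$$\big\|\theta(s/\ell)\na v(\Psi_s(y_0))\big\|_{C_*^0}\le C\big(\|\dive v\|_0+\|\curl v\|_0+\|v\|_{L^\infty}\big).$$
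Inequalities \eqref{chart} and \eqref{pert} also give $\|\na V\|_\flat\le C(\|\na v\|_0+\|v\|_{L^\infty})$. By Lemma \ref{Lflat}, the same quantity bounds the log-Lipschitz norm of $v$ on $B(y_0,r/2)$.

We may also require $r$ to be so small that $B(y_0,r)\subset\cN$ whenever $|b_0(y_0)|<\delta/2$. For such $y_0$, both local norms are bounded by $C(\|\na v\|_{L^\infty(\cN)}+\|v\|_{L^\infty})$. Taking the supremum over $y_0$ and using Lemma \ref{LA1}(iii) proves \eqref{ell} and \eqref{emb}.
\end{proof}

\section{The time increments of $F^\pm$ and $\na v^\pm$}\label{S4}

\begin{proof}[Proof of Proposition \ref{P2}]
By \eqref{id1} and \eqref{id2},
$$\p_tF^\pm=(\na z^\pm\circ Y^\pm)F^\pm=\big((\na v^\pm G^\mp)\circ\Psi_{\pm2t}\big)F^\pm.$$
So \eqref{alg} yields
\begin{equation}\label{Ft}
|\p_tF^\pm|_{0,y}\le C|\na v^\pm|_{0,\Psi_{\pm2t}(y)}\le CN.
\end{equation}

Next, differentiate the identity $b\circ Y^\pm=F^\pm b_0$ in $y$. Since $F^\pm$ is a gradient, we obtain
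\begin{equation}\label{Fs}
\p_{b_0}F^\pm=(\na b\circ Y^\pm)F^\pm-F^\pm\na b_0.
\end{equation}
Here $2b=z^+-z^-$. Each matrix $\na z^\pm\circ Y^+$ or $\na z^\pm\circ Y^-$ equals $\na v^\pm G^\mp$, possibly composed with some $\Psi_s$. Also $2\na b_0=\na v_0^+-\na v_0^-$. Hence $\|\p_{b_0}F^\pm\|_0\le CN$.

Together with \eqref{Ft} and \eqref{alg}, this gives $\|F^\pm_t-F^\pm_{t'}\|_1\le CN$. Interpolating between this bound and the time integral of \eqref{Ft} proves \eqref{Finc}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
By \eqref{id2}, $\dive z^\pm=0$ and the symmetry of $\na^2\Pi$,
$$\tr(\na v\,G)=0,\qquad \as(\na\p_tv\,G)=0.$$
For $t'<t$ in $I$, let $d=v_t-v_{t'}$. These two identities give
\begin{equation}\label{dc}
\begin{split}
\tr(\na d\,G_t)&=-\tr\big(\na v_{t'}(G_t-G_{t'})\big),\\
\as(\na d\,G_t)&=\int_{t'}^t\as\big(\na\p_\tau v_\tau\,(G_t-G_\tau)\big)\,d\tau.
\end{split}
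\end{equation}
Define
$$H=\sup_{t'<t}\frac{\|(\na v_t-\na v_{t'})/m\|_0}{|t-t'|^{1-\s}}.$$
This number is finite, because the solution is smooth and $m$ is bounded below.

The first line of \eqref{dc} and \eqref{alg} imply
$$\|\tr(\na d\,G_t)/m\|_0\le CN\Gamma|t-t'|^{1-\s}.$$
Since $\|m_2\|_\s\le C$, we have $\|G_t-G_{t'}\|_\s\le C\Gamma|t-t'|^{1-\s}$. As $1-\s>1/2$, Young's inequality (Lemma \ref{LA2}) applies to the second line of \eqref{dc} and gives
$$\|\as(\na d\,G_t)/m\|_0\le CH\Gamma|t-t'|^{2-2\s}\le C\eta H|t-t'|^{1-\s}.$$

We now treat $G_t$ as a small perturbation of the identity. Writing $\na d=\na d\,G_t+\na d\,(\Id-G_t)$, we find
$$\|\dive d/m\|_0+\|\curl d/m\|_0\le C(N\Gamma+\eta H)|t-t'|^{1-\s}.$$
Moreover, $\|d/m\|_{L^\infty}+\|\na d/m\|_{L^\infty(\cN)}\le2P|t-t'|$. Applying \eqref{ell} to $d$, we conclude that
$$H\le C(N\Gamma+P)+C\eta H.$$
It suffices to choose $\eta$ with $C\eta\le1/2$.
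\end{proof}

\section{The H\"older estimate near the zeros of $b_0$}\label{S5}

\begin{proof}[Proof of Proposition \ref{P4}]
Choose $\rho=\rho(M,\delta)\le1/4$ such that $|b_0|<2\delta$ on $B(y,4\rho)$ for every $y\in\cN$. Fix such a point $y$. Assume $T\le\rho/(2L)$, and set
$$R(t)=4\rho-2Lt,\qquad K(t)=\sum_\pm\|\om^\pm(t)\|_{C^\alpha(B(y,R(t)))},\qquad \bar K(t)=L+\sup_{t'\le t}K(t').$$
Then $R(t)\ge3\rho$, and $K(0)\le CM$ by \eqref{hyp}.

Let $0<h\le\rho$. On a disc of radius $h$, the oscillation of $z^\pm$ is at most $CLh\log(e/h)$. The interior Schauder estimate \cite{GT} for $\Delta z^\pm=\na^\perp\om^\pm$, rescaled to such discs, gives
\begin{equation}\label{sch}
\|\na z^\pm(t)\|_{C^\alpha(B(y,R(t)-h))}\le C\bar K(t)h^{-\alpha}\log(e/h)\le C\bar K(t)h^{-1/4}.
\end{equation}
Taking $t=0$, $h=\rho$ and $L=CM$ proves the first assertion.

Consider a trajectory of $z^+$ or $z^-$ which lies in $B(y,R(t))$ at time $t$. Its speed is at most $L$. So at any time $t'<t$ it lies in the disc $B(y,R(t')-L(t-t'))$. On this disc, \eqref{sch} bounds the $C^\alpha$ norm of $\na z^\pm(t')$ by $C\bar K(t)(t-t')^{-1/4}$.

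It follows that the distance between two such trajectories of the same field changes by a factor of at most $\exp(C\bar K(t)t^{3/4})$. Integrating \eqref{vort} along them, we obtain
$$K(t)\le\exp\big(C\bar K(t)t^{3/4}\big)\big(K(0)+C\bar K(t)^2t^{1/2}\big).$$
Since $K$ is continuous, $K(t)\le2K(0)+1$ on $[0,T]$ provided that $T\le T_1(L,M,\delta,\alpha)$.

By \eqref{sch}, the function $\Delta\Pi=-\tr(\na z^+\na z^-)$ is now bounded in $C^\alpha(B(y,2\rho))$. Lemma \ref{LB} gives $\|\na\Pi\|_{L^\infty}\le CL^2$. Another application of the Schauder estimate bounds $\na^2\Pi$ on $B(y,\rho)$, and this disc contains $Y_t^\pm(y)$.
\end{proof}

\section{The log-Lipschitz estimate of $z^\pm$}\label{S6}

\begin{proof}[Proof of Proposition \ref{P5}]
Let
$$N(t)=\sum_\pm\Big(\|v_t^\pm\|_{L^\infty}+\|\na v_t^\pm\|_0+\|\na v_t^\pm\|_{L^\infty(\cN)}\Big).$$
Propositions \ref{P1} and \ref{P4} show that $N(0)\le N_0$, for some $N_0=N_0(M,\delta,\alpha)\ge1$. Suppose that $T\le T_0$, $T<T^*$ and
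\begin{equation}\label{boot1}
N(t)\le2N_0,\qquad\|F_t^\pm-\Id\|_\s\le\eta\qquad\text{on }[0,T].
\end{equation}
The constants below do not depend on $T$ or $T_0$.

By \eqref{emb}, $v^\pm$ is bounded in $LL$. The maps $Y^\mp$ are bi-Lipschitz, so $\|z^\pm\|_{LL}\le L$ for some $L=L(M,\delta,\alpha)\ge1$. Take $T_0\le T_1$. By \eqref{id2}, Lemma \ref{LB} and Proposition \ref{P4},
$$\|\p_tv^\pm\|_{L^\infty}+\|\na\p_tv^\pm\|_{L^\infty(\cN)}\le C.$$
By Proposition \ref{P2},
$$\|F_t^\pm-F_{t'}^\pm\|_\s\le C|t-t'|^{3/4}.$$
For $T_0$ small, we may therefore apply Proposition \ref{P3} on $I=[0,T]$ with $m_1=m_2=1$. It gives $\|\na v^\pm_t-\na v^\pm_0\|_0\le Ct^{3/4}$. Altogether,
$$N(t)\le N_0+CT_0^{3/4},\qquad\|F_t^\pm-\Id\|_\s\le CT_0^{3/4}\qquad\text{on }[0,T].$$

If $T_0$ is small enough, both inequalities in \eqref{boot1} are strictly improved. The quantities involved are continuous in time, since the solution is smooth. Hence \eqref{boot1} holds on $[0,T_0]\cap[0,T^*[$, and \eqref{apri} follows after increasing $L$.
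\end{proof}

\section{The global weighted estimate}\label{S7}

\begin{proof}[Proof of Proposition \ref{P6}]
For $\e\le1/2$ we have $|b_0|\ge1/2$. Thus \eqref{hyp} holds with $M=2$ and $\delta=1/4$, and $\cN$ is empty. In this proof, constants depend only on $\mu$.

Fix $T\ge1$ and $0<\lambda\le T^{-2}$, and put
$$w(r)=\w r^{-\mu}+\lambda.$$
The constant $\lambda$ makes all weighted norms finite and continuous in time. It will be removed at the end. We have $|w'|\le w\le2$ and $(1-\s)\mu=(\mu+1)/2>1$. Hence, for all $r\in\R$,
\begin{equation}\label{sum}
\int_0^Tw(r\pm2t)\,dt+\sum_{0\le n\le T}\big(w(r\pm2n)+w(n)\big)^{1-\s}\le C.
\end{equation}

Let $m_1(y)=w(y_1)$ and
$$N(t)=\sum_\pm\Big(\|(v_t^\pm\mp e_1)/m_1\|_{L^\infty}+\|\na v_t^\pm/m_1\|_0\Big).$$
By \eqref{small} and \eqref{ell}, $N(0)\le C_0\e$. Set $\nu=2C_0\e$. Suppose that $T'\le T$, $T'<T^*$ and
\begin{equation}\label{boot2}
N(t)\le\nu,\qquad\|F^\pm_t-\Id\|_\s\le\eta\qquad\text{on }[0,T'].
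\end{equation}
For each integer $n$ with $0\le n\le T'$, let $I_n=[n,n+1]\cap[0,T']$ and
$$m_{2,n}^\pm(y)=\big(w(y_1\mp2n)+w(n)\big)^{1-\s}.$$

\noindent$\bullet$ \underline{The estimate of the flows.}
By \eqref{small}, $b_0^1\ge1/2$ and $b_0-e_1$ is integrable along the field lines. Thus
$$|\Psi_s(y)-y-se_1|\le C\e\qquad\text{for all }s\in\R.$$
Since $\p_tY^\mp=v^\mp\circ\Psi_{\mp2t}$, we deduce from \eqref{boot2} and \eqref{sum} that
\begin{equation}\label{pos}
|Y_t^\mp(y)-y\pm te_1|\le C\nu\le1.
\end{equation}
By \eqref{wt}, $|\na v^\mp|_{0,\Psi_{\mp2t}(y)}\le C\nu\,w(y_1\mp2t)$. Proposition \ref{P2} then gives
\begin{equation}\label{Fw}
|F^\mp_t-F^\mp_{t'}|_{\s,y}\le C\nu\,m^\pm_{2,n}(y)\,|t-t'|^{1-\s}\qquad\text{for }t,t'\in I_n.
\end{equation}
Summing over $n$ for fixed $y$ and using \eqref{sum}, we find
\begin{equation}\label{Fglob}
\|F_t^\pm-\Id\|_\s\le C\nu.
\end{equation}

\noindent$\bullet$ \underline{The estimate of the pressure.}
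By \eqref{emb}, $\|(v^\pm\mp e_1)/m_1\|_{LL}\le C\nu$. Write $w_\pm=w(x_1\pm t)$. Using \eqref{pos} and the bi-Lipschitz bound on $Y^\mp$, we get, for $0<|x-x'|\le1$,
\begin{equation}\label{zw}
|z^\pm(t,x)\mp e_1|+\frac{|z^\pm(t,x)-z^\pm(t,x')|}{|x-x'|\log(e/|x-x'|)}\le C\nu\,w_\pm.
\end{equation}

We insert this into Lemma \ref{LB}. The region $|x-x'|\le1$ contributes at most $C\nu^2w_+w_-$. In the remaining region, integrating $|x-x'|^{-3}$ in $x_2'$ gives at most $Ck(x_1-x_1')$, where $k(r)=\w r^{-2}$. Since $1<\mu\le2$, we have $k*w\le Cw$. Expanding the product of the two increments therefore yields
$$|\na\Pi|\le C\nu^2\big(w_+w_-+k*(w_+w_-)\big).$$

Now $\min(w_+,w_-)\le w(t)$, so $k*(w_+w_-)\le Cw(t)(w_++w_-)$. Also $\min(w(t),w_\mp)\le Cw_\pm$, so $w(t)w_\mp\le Cw_\pm(w_\mp+w(t))$. For either sign, we conclude that
$$|\na\Pi(t,x)|\le C\nu^2\,w_\pm\,\big(w_\mp+w(t)\big).$$
Evaluating at $x=Y_t^\mp(y)$ and using \eqref{id2} and \eqref{pos}, we obtain
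\begin{equation}\label{vt}
|\p_tv^\pm|\le C\nu^2\,m_1\,m^\pm_{2,n}\qquad\text{on }I_n.
\end{equation}

\noindent$\bullet$ \underline{The estimate of $\na v^\pm$.}
The functions $m_1$, $m^\pm_{2,n}$ and their product are weights, and $m^\pm_{2,n}\le4$. By \eqref{wt}, \eqref{Fw} and \eqref{vt}, Proposition \ref{P3} applies on $I_n$ when $\e$ is small, with $\Gamma=C\nu$, $N=\nu$ and $P=C\nu^2$. It gives
$$|\na v^\pm_t-\na v^\pm_{t'}|_{0,y}\le C\nu^2\,m_1(y)\,m^\pm_{2,n}(y)\qquad\text{for }t,t'\in I_n.$$
Sum this inequality and the time integral of \eqref{vt} over $n$, for fixed $y$. By \eqref{sum} and \eqref{wt},
$$N(t)\le C_0\e+C\nu^2.$$

For small $\e$, this bound and \eqref{Fglob} strictly improve \eqref{boot2}. So \eqref{boot2} holds on $[0,T]\cap[0,T^*[$, with constants independent of $T$ and $\lambda$. Let $\lambda\to0$ and then $T\to\infty$ in \eqref{Fw}, \eqref{Fglob} and \eqref{zw}. This gives all the assertions. For $|t-t'|\ge1$, the last inequality of \eqref{apri} follows from \eqref{Fglob}.
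\end{proof}

\section{The $L^p$ estimate and the $L^2$ estimate of differences}\label{S8}

\begin{proof}[Proof of Proposition \ref{P7}]
We keep the notation of the proof of Proposition \ref{P3}, and we write $Y=Y^\mp$. The field $d\circ Y_t^{-1}$ belongs to $W^{1,p}$, and its gradient is $(\na d\,G_t)\circ Y_t^{-1}$. The map $Y_t$ preserves the measure, and $F_t$ is bounded. The Calder\'on--Zygmund inequality therefore gives
$$\|\na d\|_{L^p}\le C_p\big(\|\tr(\na d\,G_t)\|_{L^p}+\|\as(\na d\,G_t)\|_{L^p}\big).$$

On a time interval $I$, let $H_p$ be the H\"older seminorm of exponent $1-\s$ of $\na v$, with values in $L^p$. It is finite for a smooth solution. By \eqref{dc}, \eqref{apri} and Lemma \ref{LA2},
$$H_p\le C_pL\Big(\sup_I\|\na v\|_{L^p}+|I|^{1-\s}H_p\Big).$$
If $C_pL|I|^{1-\s}\le1/4$, it follows that $\sup_I\|\na v\|_{L^p}$ is at most twice the value of $\|\na v\|_{L^p}$ at the left endpoint of $I$. We cover $[0,T]$ by finitely many such intervals and use \eqref{id2}.
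\end{proof}

\begin{proof}[Proof of Proposition \ref{P8}]
This is a variant of the argument of \cite{Y}. The differences $d^\pm=\tilde z^\pm-z^\pm$ are bounded in $H^1\cap L^\infty$ and Lipschitz in time with values in $L^2$. They satisfy
$$\p_td^\pm+\mathbb P\big(\tilde z^\mp\cdot\na d^\pm+d^\mp\cdot\na z^\pm\big)=0.$$

Let $z_h^\pm$ be the mollification of $z^\pm$ at scale $h\le1/2$. Then
$$\|\na z_h^\pm\|_{L^\infty}+h^{-1}\|z^\pm-z^\pm_h\|_{L^\infty}\le CL\log(1/h).$$
Testing the equation with $d^\pm$ and integrating by parts, we get
$$\frac12\frac d{dt}\|d^\pm\|_{L^2}^2=-\int(d^\mp\cdot\na z_h^\pm)\cdot d^\pm\,dx+\int(d^\mp\cdot\na d^\pm)\cdot(z^\pm-z_h^\pm)\,dx.$$
Hence $\frac d{dt}(D^2+h^2)\le C_L\log(1/h)(D^2+h^2)$. For $0\le t-t'\le\tau=1/C_L$, this yields
$$D(t)^2\le h^{-1}\big(D(t')^2+h^2\big).$$
Take $h=D(t')$, or let $h\to0$ if $D(t')=0$.
\end{proof}

\appendix

\section{Zygmund spaces and Young's inequality}

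\begin{lem}\label{LA1}
Let $0<\s<1$. The following statements hold on $\R$.
\begin{enumerate}
\item[(i)] One has $L^\infty\subset C_*^0$, and $C^\s_*$ is the usual H\"older algebra. Moreover,
$$\|g\|_{C^1_*}\sim\|g\|_{C^0_*}+\|g'\|_{C^0_*},\qquad\|g\|_{C^\s_*}\le\|g\|_{C^0_*}^{1-\s}\|g\|_{C^1_*}^\s.$$
\item[(ii)] One has $\|fg\|_{C^0_*}\le C_\s\|f\|_{C^\s_*}\|g\|_{C^0_*}$.
\item[(iii)] For $\s'\in[0,1]$ and fixed $\ell>0$,
$$\|g\|_{C_*^{\s'}}\sim\sup_{s_0}\big\|\theta\big((\cdot-s_0)/\ell\big)g\big\|_{C_*^{\s'}}.$$
\item[(iv)] If $\chi'$ is bounded in $C^{1/2}$ and bounded below by a positive constant, then $\|g\circ\chi\|_{C^0_*}\le C\|g\|_{C^0_*}$.
\end{enumerate}
\end{lem}

\begin{proof}
Items (i)--(iii) are classical; see \cite[Chapter 2]{BCD} and the localization principle in \cite{T}.

For (iv), write $g=g_1'+g_2$, with $g_1$ and $g_2$ bounded in $C^1_*$ by $C\|g\|_{C^0_*}$. The second differences of $\chi$ with step $h$ are $O(|h|^{3/2})$, and $g_1\in C^{2/3}$. So the second differences of $g_1\circ\chi$ are $O(|h|)$, which means that $g_1\circ\chi\in C^1_*$. Now apply (i) and (ii) to the identity $g\circ\chi=(g_1\circ\chi)'/\chi'+g_2\circ\chi$.
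\end{proof}

\begin{lem}[Young \cite{Yg}]\label{LA2}
Let $E$ and $E'$ be normed spaces of functions with $\|fg\|_E\le C\|f\|_E\|g\|_{E'}$. Let $A$ be a $C^1$ path in $E$, and let $G$ be a path in $E'$. Denote by $[A]_\kappa$ and $[G]_\kappa$ their H\"older seminorms of exponent $\kappa>1/2$. Then
$$\Big\|\int_{t'}^t\p_\tau A_\tau\,(G_t-G_\tau)\,d\tau\Big\|_E\le C_\kappa[A]_\kappa[G]_\kappa|t-t'|^{2\kappa}.$$
\end{lem}

\begin{proof}
Call the integral $J(t',t)$, and let $t''$ be the midpoint of $[t',t]$. Then
$$J(t',t)=J(t',t'')+J(t'',t)+(A_{t''}-A_{t'})(G_t-G_{t''}).$$
Iterate this identity. The products created at step $k$ add up to at most
$$C[A]_\kappa[G]_\kappa\,2^{k(1-2\kappa)}|t-t'|^{2\kappa},$$
which is summable in $k$. The $2^k$ remaining integrals add up to $O(2^{-k\kappa})$, because $A$ is $C^1$.
\end{proof}

\section{The estimate of the pressure}

Formulas of the following type are well known for the Euler system; see \cite{Co}.

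\begin{lem}\label{LB}
For a smooth solution,
$$|\na\Pi(x)|\le C\int_{\R^2}\frac{|z^+(x')-z^+(x)|\,|z^-(x')-z^-(x)|}{|x-x'|^3}\,dx'\le C'\|z^+\|_{LL}\|z^-\|_{LL}.$$
\end{lem}

\begin{proof}
We have $-\Delta\Pi=q$, where $q=\tr(\na z^+\na z^-)\in L^1\cap L^\infty$. Let $E$ be the fundamental solution of $-\Delta$. Both $\na\Pi$ and $\na E*q$ tend to zero at infinity, and their difference is harmonic. So they are equal.

Since $z^\pm$ are divergence free, for fixed $x$ we have
$$q(x')=\sum_{i,k}\p_{x'_i}\p_{x'_k}\Big[\big(z^-(x')-z^-(x)\big)^i\big(z^+(x')-z^+(x)\big)^k\Big].$$
The bracket is bounded, and it vanishes to second order at $x'=x$. We may thus integrate by parts twice in $\na E*q$ without boundary terms. The first inequality follows from $|\na^3E(x)|\le C|x|^{-3}$, and the second is immediate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} H. Bahouri and J.-Y. Chemin, \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides, {\it Arch. Rational Mech. Anal.} {\bf 127} (1994).

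\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, {\it Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BSS} C. Bardos, C. Sulem and P.-L. Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field, {\it Trans. Amer. Math. Soc.} {\bf 305} (1988).

\bibitem{CKS} R. Caflisch, I. Klapper and G. Steele, Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD, {\it Comm. Math. Phys.} {\bf 184} (1997).

\bibitem{CL} Y. Cai and Z. Lei, Global well-posedness of the incompressible magnetohydrodynamics, {\it Arch. Ration. Mech. Anal.} {\bf 228} (2018).

\bibitem{C} J.-Y. Chemin, Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 26} (1993).

\bibitem{CF} D. Cobb and F. Fanelli, Els\"asser formulation of the ideal MHD and improved lifespan in two space dimensions, {\it J. Math. Pures Appl.} {\bf 169} (2023).

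\bibitem{Co} P. Constantin, Local formulae for the hydrodynamic pressure and applications, {\it Russian Math. Surveys} {\bf 69} (2014).

\bibitem{EM} T. Elgindi and N. Masmoudi, $L^\infty$ ill-posedness for a class of equations arising in hydrodynamics, {\it Arch. Ration. Mech. Anal.} {\bf 235} (2020).

\bibitem{GT} D. Gilbarg and N. Trudinger, {\it Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{HXY} L.-B. He, L. Xu and P. Yu, On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves, {\it Ann. PDE} {\bf 4} (2018).

\bibitem{H} T. Hmidi, On the Yudovich solutions for the ideal MHD equations, {\it Nonlinearity} {\bf 27} (2014).

\bibitem{MY} C. Miao and B. Yuan, Well-posedness of the ideal MHD system in critical Besov spaces, {\it Methods Appl. Anal.} {\bf 13} (2006).

\bibitem{PZ} M. Paicu and P. Zhang, Striated regularity of 2-D inhomogeneous incompressible Navier--Stokes system with variable viscosity, {\it Comm. Math. Phys.} {\bf 376} (2020). Our numbering refers to the arXiv version of November 2017.

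\bibitem{S} P. G. Schmidt, On a magnetohydrodynamic problem of Euler type, {\it J. Differential Equations} {\bf 74} (1988).

\bibitem{T} H. Triebel, {\it Theory of Function Spaces II}, Birkh\"auser, 1992.

\bibitem{Yg} L. C. Young, An inequality of the H\"older type, connected with Stieltjes integration, {\it Acta Math.} {\bf 67} (1936).

\bibitem{Y} V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, {\it Zh. Vychisl. Mat. Mat. Fiz.} {\bf 3} (1963).

\bibitem{Z} H. Zhang, preprint on low-regularity well-posedness of the ideal incompressible MHD equations in Lagrangian coordinates.

\end{thebibliography}

\end{document}
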